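\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Ker}{Ker}
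\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Bl}{Bl}

\title{Variation of Beilinson--Bloch height pairing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the non-Archimedean part of the height pairing of algebraic cycles in families, in every codimension and with no restriction on the reduction.
We extend the pairing of Beilinson and Bloch to a class of cycles that we call admissible, and prove that admissibility is invariant under deformation.
As a result, the pairing is defined unconditionally on all smooth complete intersections of odd dimension.

For a degenerating family over a curve, we prove that the heights of the fibers come from a continuous adelic metric on Bloch's line bundle, as soon as finitely many cycles in the fibers are admissible.
This is the adelic line bundle sought by Gao and Zhang.
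Tate's formula, the Northcott property and Silverman's specialization theorem follow.
The main tool is a theory of harmonic forms at finite places that does not assume the standard conjectures.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Much of the usefulness of the N\'eron--Tate height comes from its behavior in families.
Tate \cite{Tat} showed that the height of a section of an elliptic surface, taken fiber by fiber, is a Weil height on the base.
Silverman \cite{Sil} showed that independent sections stay independent outside a set of bounded height.
Green \cite{Gre} treated abelian varieties, and DeMarco and Mavraki \cite{DM} refined Tate's theorem to a continuous adelic metric.

Beilinson \cite{Bei} and Bloch \cite{Blo84} gave a conditional definition of heights for homologically trivial cycles of any codimension.
Gao and Zhang \cite{GZ, GZ2} expect that these heights, too, are given in families by an adelic line bundle, and therefore have a Northcott property.
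They proved this for Ceresa and Gross--Schoen cycles, where the Jacobian is available.

The question splits over the places of the number field.
The Archimedean part over a curve is settled by Nakayama \cite{Nak, Nak2}; see also \cite{BP, Son}.
This paper treats the finite places.
There are two difficulties at a place of bad reduction.
The local pairing is not known to exist.
When it does exist, it involves the inverse of an intersection matrix whose size grows with the ramification of the point on the base, and no bound for this inverse is apparent.

\subsection*{Overview of the main results}
Let \(X\) be a smooth projective variety over a number field \(K_0\), and let \(v\) be a finite place.
We say that a cycle satisfies \((\mathrm{BB}_v)\) if, after an alteration, it extends to a cycle on a regular model whose \(\ell\)-adic class vanishes on the geometric fiber at \(v\).
The construction of Beilinson and Bloch rests on the hypothesis that homologically trivial cycles have this property.
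Known cases include abelian varieties \cite{Kun01}.

We introduce a weaker property, \emph{\(v\)-admissibility}, which is stable under correspondences.
A cycle is \emph{admissible} if it is homologically trivial and \(v\)-admissible for every finite \(v\).

\begin{thm} \label{thm:A}
\begin{enumerate}
\item There is a real height pairing between admissible Chow classes whose codimensions add up to \(\dim X+1\).
It is a sum of local pairings, and it extends the pairing of Beilinson and Bloch.
\item Take a cycle on a smooth projective family over a smooth connected variety.
If its restriction to one fiber is \(v\)-admissible, then so is its restriction to every fiber.
\item Every homologically trivial cycle on a smooth complete intersection of odd dimension in a projective space is admissible.
\end{enumerate}
\end{thm}

For instance, by (2), a homologically trivial cycle is \(v\)-admissible if it deforms to a cycle on a variety with good reduction at \(v\).

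Now let \(\pi\colon X\to S\) be a surjection from a smooth connected projective variety of dimension \(d+1\) to a smooth projective curve.
Call a cycle on \(X\) \emph{fiberwise admissible} if its pull-backs to one smooth fiber, and to desingularizations of the components of the singular fibers, are admissible.
The homological triviality of these pull-backs is the condition imposed in \cite[\S 11]{Nak}.
The rest is implied by finitely many instances of the hypothesis of Beilinson and Bloch.

Let \(Z, W\) be properly intersecting cycles on \(X\) of codimensions \(m\) and \(d+1-m\).
Put \(B = \pi_*(Z\cdot W)\), so that \(\cO(B)\) is the line bundle given by Bloch's biextension \cite{Blo89}, \cite[\S 7]{Nak}.
We say that we are in the \emph{primitive case} if, for an ample divisor \(L\) and \(e = d+1-2m\geq 0\), the class of \(W\) is \((-1)^mL^eZ\) and \(L^{e+1}Z\) vanishes in the Chow group of the generic fiber.

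\begin{thm} \label{thm:B}
Suppose that \(Z\) and \(W\) are fiberwise admissible.
Then \(\cO(B)\) has an adelic metric, continuous on the whole of \(S\) at every place, whose height function satisfies
\[
h_{\ol B}(s) = \langle Z_s, W_s\rangle
\]
for all but finitely many \(s\in S(\ol{K_0})\).
In the primitive case, the metric is semipositive at every place.
\end{thm}

In particular, \(\langle Z_s, W_s\rangle\) is a Weil height for \(B\) up to a bounded function.
If \(\deg(Z\cdot W)>0\), then it is bounded below and has the Northcott property.

\begin{cor} \label{cor:C}
Let \(\Lambda\subseteq\CH^m(X)_\bQ\) be a finite-dimensional subspace on which the form \((-1)^mL^{d+1-2m}Z^2\) is positive definite, where \(2m\leq d+1\).
If \(\pi\) has singular fibers, assume that the elements of \(\Lambda\) are admissible on the desingularizations of their components.
Then the points \(s\) with smooth fiber at which \(\Lambda\to\CH^m(X_s)_\bQ\) is not injective have bounded height.
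\end{cor}

We state what is not proved.
We do not show that all homologically trivial cycles are admissible.
Our local pairing involves one auxiliary choice for each prime number, and we know its independence of this choice only when one of the two cycles satisfies \((\mathrm{BB}_v)\).
We do not treat bases of higher dimension in Theorem \ref{thm:B}, nor the nonnegativity of the global height.

\subsection*{Harmonic forms at a finite place}
Bloch, Gillet and Soul\'e \cite{BGS}, K\"unnemann \cite{Kun98} and Zhang \cite{Zha20} developed a Hodge theory for cycles on a degenerate fiber, assuming the standard conjectures for its strata.
We follow their scheme, but replace cycles on the strata by a real quotient of the motivated cycles of Andr\'e \cite{And}.
The intersection numbers of motivated cycles are a priori \(\ell\)-adic.
We show that they have a real realization in which the Hodge--Riemann relations hold (Theorem \ref{thm:real}).
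In particular, this gives the weak inequality in the standard conjecture of Hodge type.

The positivity comes from the hard Lefschetz theorem.
A primitive class with a rational square of the wrong sign gives two birational models for which a transfer operator has a rational eigenvalue \(c>1\).
Here we use singular hypersurfaces through a cycle, as Thomas \cite{Tho} does.
The hard Lefschetz theorem on an auxiliary variety excludes \(c>4\), whatever the dimension.
The tensor power trick, as in Deligne's work on the Weil conjectures, then excludes \(c>1\).

\subsection*{Application to families}
We apply the Hodge theory to the total space and let the polarization grow in the direction of the base.
In the limit, the harmonic representative of a cycle vanishes along the fibers, so it computes the local heights of the fibers simultaneously.
The Hodge--Riemann relations make the local height convex on the skeleton of the base.
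The same relations on the singular fibers bound it from below near the punctures.

\subsection*{Organization of this paper}
Part \ref{part:1} takes place over the residue field and constructs the real classes.
Part \ref{part:2} contains the linear algebra, the definition of the pairing and the proof of Theorem \ref{thm:A}.
Part \ref{part:3} proves the non-Archimedean analog of the theorem of \cite{Nak}, and deduces Theorem \ref{thm:B} and Corollary \ref{cor:C}.

\part{Positivity over the residue field} \label{part:1}

The goal of this part is Theorem \ref{thm:real}.
Section \ref{sec:Lef} excludes rational squares of the wrong sign, and \S\ref{sec:Real} converts this into an inequality.

\section{General notations}
Chow groups have rational coefficients.
We often omit pull-backs from the notation.
Fix a prime \(p\) and a prime \(\ell\neq p\), and put \(k = \ol{\mathbb F}_p\).
We write \(H^*\) for \(\bQ_\ell\)-cohomology over \(k\) and trivialize the Tate twist.
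In this part, varieties are smooth and projective over \(k\).
The letter \(K\) denotes a finite extension of the completed maximal unramified extension of \(\bQ_p\), with uniformizer \(\varpi\).

We use freely that an integral projective scheme over \(k\), \(\cO_K\) or a number ring has a regular projective alteration on which a given proper closed subset becomes a strict normal crossing (snc) divisor \cite{dJ}, \cite[Theorem 1.2.5]{Tem}.
Metrics are as in \cite{Zha95}, with real coefficients allowed.
A model metric is semipositive if it has nonnegative degree on all vertical curves, and a uniform limit of such metrics is also called semipositive.

\section{A consequence of the hard Lefschetz theorem} \label{sec:Lef}

\begin{lem} \label{lem:HL}
Let \(Y\) be a variety of dimension \(n+1\) with a semiample \(\bQ\)-divisor \(L\).
Let \(U\subseteq Y\) be an open subset that meets no curve of \(L\)-degree \(0\).
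Take \(y\in H^n(Y)\) with \(Ly = 0\), and \(\eta\in H^{n+2}(Y)\) vanishing on each irreducible component of \(Y\setminus U\).
Then \(y\cdot\eta = 0\).
\end{lem}

\begin{proof}
Write \(L\) as the pull-back of an ample class by \(f\colon Y\to\ol Y\) with connected fibers.
Then \(f\) is an isomorphism over \(f(U)\).
The decomposition theorem gives \(Rf_*\bQ_\ell[n+1] = \bigoplus P_i[-i]\) with \(P_i\) pure and perverse, and \(P_i|_{f(U)} = 0\) for \(i\neq0\).
The operator \(L\) respects the induced decomposition of cohomology, and \(L\colon H^{-1}(\ol Y,P_0)\to H^1(\ol Y,P_0)\) is bijective \cite[5.4.5, 5.4.10]{BBD}.
Hence \(y|_U = 0\).

The kernel of the restriction from \(H^{n+2}(Y\setminus U)\) to the components has weights less than \(n+2\), while \(H^{n+2}(Y)\) is pure of weight \(n+2\) \cite{Del}.
So \(\eta\) vanishes on \(Y\setminus U\) and comes from \(H^{n+2}_c(U)\).
\end{proof}

The point of the next lemma is that its constant does not depend on the dimension.

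\begin{lem} \label{lem:four}
Let \(V\) be a variety of dimension \(n\) with globally generated line bundles \(L_1,L_2\).
Let \(D_1\in|2L_1-L_2|\) and \(D_2\in|L_2-L_1|\) be reduced divisors with smooth components.
Assume that \(D_2\) contains every curve of \((L_1+L_2)\)-degree \(0\).
Let \(N_i\subseteq H^n(V)\) be spanned by the Gysin images of the classes \(x\) on components of \(D_i\) with \(L_ix = 0\).

Take \(\tau_1,\tau_2\in H^n(V)\), both killed by \(L_1\) and \(L_2\), such that \(\tau_i\) vanishes on each component of \(D_i\).
Suppose that
\[
\tau_2-C\tau_1\in N_1,\qquad \tau_2-\tau_1\in N_2
\]
for a rational number \(C>4\).
Then \(\tau_2^2 = 0\).
\end{lem}

\begin{proof}
Let \(\xi\) be the tautological quotient bundle on \(P = \bP(L_1\oplus L_2)\), and let \(t_i\) be the tautological section of \(\xi-L_i\).
The sections \(S_1 = \{t_2 = 0\}\) and \(S_2 = \{t_1 = 0\}\) satisfy \(\xi|_{S_i} = L_i\).
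For each \(i\), blow up the components of \(D_i\) one after another, each time inside the current strict transform of \(S_i\cong V\).
We obtain a smooth variety \(Y\).
The final strict transform is \(\wt S_i = S_i-G_i\), where \(G_i\) is the sum of the total transforms of the exceptional divisors over \(S_i\).
If \(d_i\) is an equation of \(D_i\), the ideals \((t_2,d_1)\) and \((t_1,d_2)\) become \(\cO(-G_1)\) and \(\cO(-G_2)\).

The sections \(t_2H^0(\xi)\) and \(d_1t_1^2\) show that \(\xi+\wt S_1\) is globally generated.
The sections \(t_1\) and \(d_2t_2\) show the same for \(\wt S_2\).
Put \(\alpha = 2/(C-2)\in(0,1)\).
Then
\[
L = \xi+\alpha\wt S_1+\wt S_2 = (1-\alpha)\xi+\alpha(\xi+\wt S_1)+\wt S_2
\]
is semiample.
Let \(U\) be the part of \(P\setminus(S_1\cup S_2)\) over \(V\setminus D_2\).
A curve of \(L\)-degree \(0\) meeting \(U\) would have \(\xi\)-degree \(0\) and nonnegative degree on \(S_1 = \xi-L_2\) and \(S_2 = \xi-L_1\).
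It would have degree \(0\) on \(L_1+L_2\), hence be a fiber of \(P\), which is absurd.

For a class \(x\) on a component of \(D_i\) with \(L_ix = 0\), pull \(x\) back to the corresponding exceptional divisor, take its Gysin image, and pull this back to \(Y\).
The result is killed by \(\xi\).
It restricts to the Gysin image of \(x\) on \(\wt S_i\), and to \(0\) on the other section.
Adding such classes to \(\sigma = \tau_2-2\tau_1\), we obtain \(y\in H^n(Y)\) with
\[
\xi y = \xi\sigma,\qquad y|_{\wt S_1} = (C-2)\tau_1,\qquad y|_{\wt S_2} = -\tau_2.
\]
The assumptions on \(\tau_i\) give \(G_i\tau_i = 0\), so \(\wt S_i\tau_i = S_i\tau_i = \xi\tau_i\).
Therefore
\[
Ly = \xi\bigl(\sigma+\alpha(C-2)\tau_1-\tau_2\bigr) = 0.
\]
Each component of \(Y\setminus U\) maps into \(S_1\), \(S_2\) or \(D_2\), so \(\eta = \xi\tau_2\) vanishes on it.
Lemma \ref{lem:HL} gives \(0 = y\cdot\eta = \sigma\cdot\tau_2\).
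Since \(\tau_2\) is orthogonal to \(N_2\), we have \(\tau_1\tau_2 = \tau_2^2\), and \(\sigma\cdot\tau_2 = -\tau_2^2\).
\end{proof}

\begin{prop} \label{prop:neg}
Let \(X\) be a connected variety of dimension \(2m\geq4\) with an ample divisor \(L\).
Let \(\gamma\) be the primitive part of an algebraic class in \(H^{2m}(X)\).
Then \(g = (-1)^m\gamma^2\) is not a negative rational number.
\end{prop}

\begin{proof}
Suppose that it is.
We first smooth the cycle, following Kleiman \cite{Kle}.
A nonzero multiple of the cycle is the Chern character of \([\cE]-r[\cO(aL)]\) for a vector bundle \(\cE\) of rank \(r\geq m\).
Twist \(\cE\) by a power of \(L\) so that it is ample and its sections separate \(1\)-jets.
The primitive part of \(c_m(\cE)\) is a nonzero multiple of \(\gamma\).
General sections are transverse to the rank strata, so the degeneracy locus \(Z\) of \(r-m+1\) general sections is smooth; the next stratum has codimension \(2m+2\) and is empty.
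It is connected, being the zero locus of a section of the ample bundle \(\cE\boxtimes\cO(1)\) on \(X\times\bP^{r-m}\).
Here we use Sommese's theorem \cite[Theorem 7.1.1]{Laz}, whose proof by affine vanishing is valid over \(k\).
After rescaling \(\gamma\), we have \([Z] = \gamma+Ax\), where \(A\) is a large multiple of \(L\) and \(x\in H^{2m-2}(X)\).

Let \(H\in|A|\) be general among the divisors containing \(Z\).
Its strict transform \(\hat H\) is a smooth ample divisor of \(\Bl_ZX\).
Its singular points are the finitely many zeros of a section of \(N_Z^\vee\otimes A\).
Put \(\theta = c_m(N_Z^\vee\otimes A)\geq0\).
Take a general \(H'\in|2A|\), so that \(B = H\cap H'\) and \(Z\cap H'\) are smooth.
Let \(\wt X = \Bl_BX\), with exceptional divisor \(E\) and strict transforms \(\wt H\cong H\) and \(\wt Z\cong Z\).
The bundles \(L_1 = A\) and \(L_2 = 2A-E\) are globally generated, their sum is ample, and \(L_2\) is trivial on \(\wt H\).
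We have \(E\in|2L_1-L_2|\) and \(\wt H\in|L_2-L_1|\).

Put \(u = [\wt Z]-[\wt H]x\).
Its push-forward to \(X\) is \(\gamma\), so \(u-\gamma\) is the Gysin image from \(E\) of a class \(\epsilon\in H^{2m-2}(B)\).
By the weak Lefschetz theorem, \(A\gamma = 0\) gives \(\gamma|_{H'} = 0\), hence \(\gamma|_E = 0\).
We have \(L_2u = 0\).
Pushing this forward shows that the Gysin image of \(\epsilon\) in \(X\) is zero, so \(A\epsilon = 0\) by the weak Lefschetz theorem again.
Thus \(L_1\) and \(L_2\) kill both \(\gamma\) and \(u\).

The sequence \(0\to N_{\wt Z}\to N_Z\to A|_{Z\cap H'}\to0\) gives \(c(N_{\wt Z}) = c(N_Z)(1-A)/(1+A)\), whence \(\wt Z^2+Z^2 = 2(-1)^m\theta\).
As \(\wt H|_{\wt Z} = -A\), we get
\[
u^2 = u\cdot\wt Z = \wt Z^2+Ax\cdot Z = \wt Z^2+Z^2-\gamma^2 = (-1)^m(2\theta-g).
\]
Set
\[
\kappa = \frac{g}{2\theta-g}<0,\qquad c = 1-\kappa>1,\qquad \sigma_1 = \gamma,\qquad \sigma_2 = \gamma-\kappa u.
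\]
Then \(\sigma_2\cdot\wt Z = \sigma_2\cdot u = 0\), so \(\sigma_2|_{\wt Z} = 0\) by connectedness.
Also \(\sigma_2^2 = c\gamma^2\neq0\).

Let \(V = \Bl_{\wt Z}\wt X\), with exceptional divisor \(G\).
The preimage \(D_1\) of \(E\) is smooth because \(\wt Z\) is transverse to \(E\).
The preimage of \(\wt H\) is \(D_2 = \hat H+G\).
The class \(\sigma_2\) vanishes on \(G\).
It vanishes on \(\hat H\) by duality: the group \(H^{2m-2}(\hat H) = H^{2m-2}(\Bl_ZX)\) is spanned by classes from \(X\) and classes supported over \(Z\), and we know that \(\wt H\sigma_2 = 0\) and \(\sigma_2|_{\wt Z} = 0\).
In the notation of Lemma \ref{lem:four},
\[
\sigma_2-c\sigma_1 = -\kappa(u-\gamma)\in N_1,\qquad \sigma_2-\sigma_1 = -\kappa u\in N_2.
\]
Now pass to \(V^N\), replacing \(L_i\) and \(D_i\) by the sums of their pull-backs.
By telescoping, \(\tau_i = \sigma_i^{\otimes N}\) satisfy the assumptions of Lemma \ref{lem:four} with \(C = c^N\) once \(c^N>4\).
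But \(\tau_2^2\neq0\).
\end{proof}

\section{Real classes} \label{sec:Real}

\begin{thm} \label{thm:real}
One can attach to each variety \(V\) a finite-dimensional commutative graded \(\bR\)-algebra \(\cA(V)\) with the following properties.
\begin{enumerate}
\item It is a quotient of \(\mathrm{Mot}(V)\otimes_\bQ\bR\), where \(\mathrm{Mot}(V)\subseteq H^{2*}(V)\) is a \(\bQ\)-subalgebra containing the algebraic classes.
Algebraic correspondences preserve \(\mathrm{Mot}\) and act on \(\cA\), and \(\cA(\mathrm{point}) = \bR\).
\item If \(\dim V = n\), then the pairing \(\cA^j(V)\times\cA^{n-j}(V)\to\bR\) is perfect.
For an ample \(\bQ\)-divisor \(L\) and \(2j\leq n\), the map \(L^{n-2j}\colon\cA^j(V)\to\cA^{n-j}(V)\) is bijective, and \((-1)^j\int L^{n-2j}x^2>0\) for all nonzero primitive \(x\in\cA^j(V)\).
\end{enumerate}
\end{thm}

By (1), identities such as the projection formula pass from cohomology to \(\cA\).

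In the proof, varieties are polarized and may be disconnected, and products have the product polarization.
Let \(\Lambda\) complete \(L\) to an \(\mathfrak{sl}_2\)-triple on \(H^*(V)\).
The Weyl element \(\bw = e^Le^{-\Lambda}e^L\) is self-adjoint and compatible with the K\"unneth formula.
Put \(\star = (-1)^j\bw\) on \(H^{2j}\), and define a symmetric form on even cohomology by
\[
\langle\alpha,\beta\rangle = \int\alpha\cdot\star\beta,\qquad \|\alpha\|^2 = \langle\alpha,\alpha\rangle.
\]
Suppose that \(V\) is connected of dimension \(n\) and that \(\alpha = \sum L^{j-a}\alpha_a\) is a Lefschetz decomposition, where \(a\leq\min(j,n-j)\).
Then \(\|\alpha\|^2\) is a combination, with positive rational coefficients, of the numbers
\[
\nu_a(\alpha) = (-1)^a\int L^{n-2a}\alpha_a^2.
\]
Let \(\Sigma\subseteq\bQ_\ell\) be the set of the numbers \(\|\alpha\|^2\) for all algebraic classes on all varieties.
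It contains \(\bQ_{\geq0}\), and it is closed under sums and products because we can take disjoint unions and products.
So \(R = \Sigma-\Sigma\) is a ring, and it contains \(\langle\alpha,\beta\rangle\) for algebraic \(\alpha,\beta\).

\begin{lem} \label{lem:proper}
We have \(-1\notin\Sigma\).
\end{lem}

\begin{proof}
Pulling back to the product of the connected components, we write an element of \(\Sigma\) as \(\sum c_{ia}\nu_a(\alpha_i)\).
Here \(c_{ia}\in\bQ_{>0}\), and \(\alpha_i\) is algebraic of codimension \(j_i\) on a single connected \(V\) of dimension \(n\).
Take \(N\equiv n\pmod 2\) large, put \(2m = n+N\), and let \(h\) be the polarization of \((\bP^1)^N\).
The primitive algebraic classes of \((\bP^1)^N\) in codimension \(b = (N-n)/2+a\) form a positive definite rational quadratic space for \(\nu_b\), of large rank.
So we can choose mutually orthogonal classes \(\beta_{ia}\) there with \(\nu_b(\beta_{ia}) = (n-2a+1)c_{ia}\).
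Put
\[
\zeta = \sum_{i,a}\alpha_i\times h^{n-a-j_i}\beta_{ia}\in H^{2m}(V\times(\bP^1)^N).
\]
Only pairs of Lefschetz strings of equal length contribute to its primitive part \(\gamma\).
If primitive classes \(x,y\) generate strings of length \(e+1\), then the primitive part of \(L^sx\times h^{e-s}y\) is \(\pm\frac1{e+1}\sum_t(-1)^tL^tx\times h^{e-t}y\).
It follows that \((-1)^m\gamma^2 = \sum c_{ia}\nu_a(\alpha_i)\).
Apply Proposition \ref{prop:neg}.
\end{proof}

Call \(x\in R\) \emph{bounded} if \(N\pm x\in\Sigma\) for some integer \(N\).
The bounded elements form a \(\bQ\)-subalgebra.

\begin{lem} \label{lem:bounded}
Every element of \(R\) is bounded.
\end{lem}

\begin{proof}
Call an algebraic class \(\alpha\) bounded if \(\|\alpha\|^2\) is.
By the parallelogram law, bounded classes form a vector space.

The class \(\star\Delta_V\) acts on \(H^a(V)\) by \((-1)^a\), so \(b = \|\Delta_V\|^2\) is the total Betti number.
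If \(u\) is an algebraic correspondence from \(V\) and \(\beta = u_*\alpha\), then \(\langle\alpha\times u,\Delta_V\times\beta\rangle = \|\beta\|^2\).
Hence
\[
b\|\alpha\|^2\|u\|^2-\|\beta\|^2 = b^{-1}\|b\,\alpha\times u-\Delta_V\times\beta\|^2\in\Sigma.
\]
So \(u\) preserves boundedness if \(\|u\|^2\) is rational.
This applies to the graph of a projection \(V\times\bP^N\to V\).
It also applies to the graph of the inclusion \(i\) of a smooth divisor in a multiple of \(L\).
Indeed, \(\|u\|^2\) is then, up to sign, the Lefschetz number of \(i_*\bw i^*\bw\).
Since \(i^*\) preserves primitive classes, this operator acts on each piece of the Lefschetz decomposition by a rational scalar.

We show that a cycle \(\alpha\) of dimension \(j\) on a connected \(V\) of dimension \(n\) is bounded, by induction on \(j\).
The case \(j = 0\) is clear.
The induction hypothesis for \(L\alpha,L^2\alpha,\dots\) shows that \(\nu_a(\alpha)\) is bounded for \(a<j\).
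This suffices if \(2j>n\).
If \(2j = n\), it suffices because \(\sum(-1)^a\nu_a(\alpha) = \alpha^2\) is rational.
If \(2j<n\), an alteration reduces us to the image of a smooth \(j\)-dimensional subvariety of \(V\times\bP^N\).
This subvariety lies in a chain of smooth hypersurface sections ending in dimension \(2j\) \cite{KA}.
We conclude by the case \(2j = n\) and the previous paragraph.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
We use the representation theorem of Kadison, Krivine and Dubois \cite[Theorem 5.4.4]{Mar}.
It says that if a subsemiring \(\Sigma\supseteq\bQ_{\geq0}\) of a commutative \(\bQ\)-algebra omits \(-1\) and makes every element bounded, then some ring homomorphism to \(\bR\) is nonnegative on \(\Sigma\).
By Lemmas \ref{lem:proper} and \ref{lem:bounded} we can fix such a homomorphism \(\iota\colon R\to\bR\).
The pair \((\ell,\iota)\) is the choice mentioned in the introduction.

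As in \cite{And}, let \(\mathrm{Mot}(V)\) consist of the classes \(u_*(\star\beta)\), where \(\beta\) is algebraic on some \(V'\) and \(u\) is an algebraic correspondence from \(V'\) to \(V\).
These classes are stable under sums, exterior products and algebraic correspondences, hence under cup products and compositions.
We have \(\mathrm{Mot}(\mathrm{point}) = R\).
The correspondences \(\star\Delta\) and \(\star(\Delta_*L)\) are \(\pm\bw^2\) and \(\pm\Lambda\bw^2\).
So \(\Lambda\) and \(\star\) preserve \(\mathrm{Mot}(V)\), for any polarization.

We claim that \(\iota\|\gamma\|^2\geq0\) for \(\gamma = u_*(\star\beta)\).
Adding a point to \(V'\), we may assume that \(\iota\|\beta\|^2>0\).
On \(V\times V'^N\), let \(u_i\) be the product of \(u\), placed on \(V\) and the \(i\)-th factor, with \(\beta\) on all the other factors.
Then
\[
\Bigl\|\sum_iu_i\Bigr\|^2 = N\|\beta\|^{2N-4}\bigl(\|u\|^2\|\beta\|^2+(N-1)\|\gamma\|^2\bigr)\in\Sigma.
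\]
Letting \(N\to\infty\) proves the claim.

Define \(\cA(V)\) as the quotient of \(\mathrm{Mot}(V)\otimes_\bQ\bR\) by the radical of \(\iota(\int xy)\).
The radical is stable under products, correspondences, \(\Lambda\) and \(\star\), by adjunction.
The quotient is finite-dimensional, because Gram determinants of size greater than \(\dim H^*(V)\) vanish in \(R\).
The action of \(\mathfrak{sl}_2\) gives the hard Lefschetz property.
The form \(\iota\langle\ ,\ \rangle\) on \(\cA(V)\) is semidefinite and nondegenerate, which gives the last assertion.
\end{proof}

\part{The height pairing} \label{part:2}

We now use \(\cA\) on the special fiber of a regular model.
Section \ref{sec:Lin} isolates the linear algebra.
It will be applied to special fibers over \(\cO_K\) and also to fibers over a curve.

\section{Lefschetz modules} \label{sec:Lin}

A finite-dimensional graded \(\bR[M]\)-module, where \(\deg M = 1\), is a sum of strings.
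We give the string occupying the degrees \(a,\dots,b\) the \emph{weight} \(a+b\).
A module has weights \(\geq n\) (resp.~\(\leq n\)) if and only if \(M^{n-2j}\) is injective (resp.~surjective) from degree \(j\) to degree \(n-j\) for all \(j\leq n/2\).
Lower bounds therefore pass to submodules, and upper bounds to quotients.

A \emph{Lefschetz module} of dimension \(n\) is such a module \(C\) with a symmetric pairing \((\ ,\ )\) for which \(M\) is self-adjoint and Theorem \ref{thm:real}(2) holds.
It is pure of weight \(n\).
A submodule that is pure of weight \(n\) is again a Lefschetz module.
An isotropic submodule contains no nonzero primitive element, so it has weights \(\geq n+1\).

The first lemma is a form of the descent lemma of \cite{CKS}.
The second abstracts results of \cite{BGS, Zha20}.

\begin{lem} \label{lem:phi}
Let \(C\) be a Lefschetz module of dimension \(n\).
Let \(\phi\) be a self-adjoint \(\bR[M]\)-linear operator of degree \(1\) with \(\phi^2 = 0\), and put \(I = \Ima\phi\).
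Then \(I\) is pure of weight \(n+1\), and \(\Ker\phi/I\) is a Lefschetz module of dimension \(n\).
Each primitive element of the latter has a unique primitive lift.
\end{lem}

\begin{proof}
The submodule \(I\) is isotropic, so its weights are \(\geq n+1\).
The pairing
\begin{equation} \label{eq:I}
(\phi a,\phi b)_I = (a,\phi b)
\end{equation}
is perfect of total degree \(n+1\), so \(I\) is pure.
Hence, if \(x\in\Ker\phi\) has degree \(j\leq n/2\) and \(M^{n+1-2j}x\in I\), there is exactly one primitive element in \(x+I\).
If moreover \(M^{n-2j}x\in I\), this element is isotropic and so vanishes.
Thus \(\Ker\phi/I\) has weights \(\geq n\).
It is pure by self-duality, and the primitive lifts give the positivity.
\end{proof}

\begin{lem} \label{lem:r}
Let \(r\colon C\to C'\) be an \(\bR[M]\)-linear map of degree \(0\) between Lefschetz modules of dimensions \(n\) and \(n-1\), with adjoint \(r^t\).
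Put \(\phi = r^tr\) and \(I = \Ima\phi\), and assume that \(r\phi = 0\).
\begin{enumerate}
\item \(\Ker r/I\) is a Lefschetz module of dimension \(n\).
\item \(\Ker r\cap\Ima r^t = I\). If \(rr^t = 0\), then \(\Ker r = \Ker\phi\).
\item If \(u\in I^j\), \(e = n+1-2j\geq0\) and \(M^{e+1}u = 0\), then \((-1)^j(u,M^eu)_I\leq0\).
\end{enumerate}
\end{lem}

\begin{proof}
The module \(J = r(\Ker\phi)\) is orthogonal to \(\Ima r\), hence isotropic in \(C'\), so its weights are \(\geq n\).
It is a quotient of \(\Ker\phi/I\), so it is pure of weight \(n\).
The kernel \(\Ker r/I\) is then pure, which proves (1).
Since \(\Ima r^t = (\Ker r)^\perp\), the first part of (2) is the nondegeneracy of \(\Ker r/I\).
If \(rr^t = 0\), it gives \(\Ima r^t = I\), and we take orthogonal complements.

For (3), write \(u = \phi a\).
Then \(M^{e+1}ra\in J\).
By purity there is \(x\in J^{j-1}\) such that \(y = ra-x\) is primitive in \(C'\).
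We have \((u,M^eu)_I = (y,M^ey)\), and \(y\) has degree \(j-1\).
\end{proof}

\begin{lem} \label{lem:limit}
Let \(\phi\) and \(F\) be commuting operators on \(C\), both as in Lemma \ref{lem:phi}, and put \(I = \Ima\phi\).
Assume that \(M_T = M+TF\) makes \(C\) a Lefschetz module for all rational \(T\geq0\).
Take \(z\in\Ker\phi\) of degree \(j\), with \(e = n-2j\geq0\), such that \(Fz\) and \(M^{e+1}z\) lie in \(I\).
Then there is \(z'\in z+I\) with \(Fz' = 0\) and \(M^{e+1}z'\in\Ima F\).
\end{lem}

\begin{proof}
By Lemma \ref{lem:phi}, there is a unique \(z_T\in z+I\) that is primitive for \(M_T\).
It is a rational function of \(T\), and \((z_T,M_T^ez_T) = (z,M^ez)\) is constant.

We rescale as in Schmid's theory \cite{Sch}.
Choose a graded splitting \(C = C_{-1}\oplus C_0\oplus C_1\) with \(C_{-1} = \Ima F\) and \(C_{-1}\oplus C_0 = \Ker F\).
Let \(g_T\) act on \(C_i\) by \(T^{-i/2}\).
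As \(T\to\infty\), the pairing \((g_Tx,g_Ty)\) tends to a perfect pairing, and \(g_T^{-1}M_Tg_T\) tends to \(\operatorname{gr}M+F\).
By Lemma \ref{lem:phi} for \(F\), the modules \(C_0\) and \(C_1\) are pure of weights \(n\) and \(n-1\) for \(\operatorname{gr}M\).
Since \(C_1\oplus C_{-1} = C_1\otimes\bR[F]/F^2\), the limit operator has the hard Lefschetz property.
The limit forms on primitive parts are thus nondegenerate, and they are definite by continuity.

It follows that \(g_T^{-1}z_T\) is bounded.
So \(z_T = O(T^{1/2})\) and \(Fz_T = O(T^{-1/2})\).
Being rational in \(T\), the element \(z_T\) has a limit \(z'\), and \(Fz' = 0\).
Finally, \(M^{e+1}z_T\in\Ima F\) for all \(T\).
\end{proof}

\section{Construction of the pairing} \label{sec:Pair}

A \emph{model} is a regular flat projective \(\cO_K\)-scheme \(\cX\) whose special fiber \(\cX_k = \sum e_iY_i\) has snc support.
We use intersection theory with rational coefficients on regular schemes \cite[Chapter 20]{Ful}, \cite{KT}.
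For projective \(\cX\)-schemes \(T,T'\), it provides a commutative and associative product \(\CH(T)\otimes\CH(T')\to\CH(T\times_\cX T')\) satisfying the projection formula.

\subsection*{Vertical classes}
For a projective \(k\)-scheme \(T\), let \(\cA_*(T)\) be the quotient of \(\bigoplus_V\cA(V)\otimes\CH(V\times T)\) by the relations \(u_*x\otimes\Gamma = x\otimes(\Gamma\circ u)\).
Here \(V\) runs through the smooth projective varieties, and \(u\) through the correspondences between them.
This is \(\cA(T)\) if \(T\) is smooth.
Push-forwards and the above products commute with composition with \(u\), so they extend to \(\cA_*\) with the same formal properties.
A \emph{vertical class} on \(\cX\) is an element of \(\cA_*(\cX_k)\).

Put \(C = \bigoplus\cA(Y_i)\) and \(C' = \bigoplus_{i<j}\cA(Y_i\cap Y_j)\), with the pairings weighted by \(e_i\) and \(e_ie_j\).
They are Lefschetz modules for any ample class on \(\cX\).
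Let \(r\colon C\to C'\) be the difference of the restrictions, and put \(\phi = r^tr\).
We call
\[
\Omega(\cX) = \Ker r,\qquad I(\cX) = \Ima\phi
\]
the spaces of \emph{closed} and \emph{exact forms}.
The \emph{curvature} of a cycle or of a vertical class is the closed form given by its restrictions to the \(Y_i\).

For \(a\in C\), let \([a]\) be the push-forward of \(\sum e_ia_i\) to \(\cX_k\).
The Mayer--Vietoris sequence for Chow groups shows that this identifies \(\cA_*(\cX_k)\) with \(C/\Ima r^t\).
Since \(\sum e_iY_i\) is principal, the curvature of \([a]\) is \(-\phi a\).
In particular \(r\phi = 0\).
By Lemma \ref{lem:r},
\[
\cH(\cX) = \Omega(\cX)/I(\cX)
\]
is a Lefschetz module.
We have \(\phi(a)x = \phi(ax)\) for closed \(x\), so it is also a ring.
Closed and exact forms pull back along morphisms of models.
The curvature of an extension defines \(\cl\colon\CH(\cX_K)\to\cH(\cX)\).

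\begin{lem} \label{lem:corr}
Chow correspondences \(\Gamma\) between generic fibers of models act on \(\cH\), compatibly with composition, and \((\Gamma x,\cl Z) = (x,\cl({}^t\Gamma Z))\).
\end{lem}

\begin{proof}
The vertical classes of curvature zero form the space \(\Ker\phi/\Ima r^t\), which is dual to \(\cH(\cX)\).
By Lemma \ref{lem:r}(2), the map \(a\mapsto[a]\) from \(\cH(\cX)\) to this space is injective, hence bijective.

Cycles on \(\cX_1\times_{\cO_K}\cX_2\) act on vertical classes and compose, as in \cite{CH}.
By alterations, such a cycle is a combination of images of models and of smooth \(k\)-varieties, each acting by a pull-back followed by a push-forward.
Those of the first kind preserve vanishing curvature, since it means orthogonality to all vertical classes.
Those of the second kind kill the classes of curvature zero.
So the action on these classes depends only on the generic fiber of the cycle.
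The last identity is the projection formula.
\end{proof}

\subsection*{The local pairing}
\begin{defi}
Let \(X\) be smooth and projective over \(K\).
A class \(Z\in\CH(X)\) is \emph{admissible} if \(\cl(f^*Z) = 0\) for every model \(\cX\) and every morphism \(f\colon\cX_K\to X\).
\end{defi}

By Lemma \ref{lem:corr}, admissible classes are stable under correspondences, and it suffices to test one alteration of each component of \(X\).
A divisor of degree \(0\) on a connected curve is admissible.
Over a number field, \(v\)-admissible means admissible over the field \(K\) attached to \(v\).
Clearly \((\mathrm{BB}_v)\) implies this.

Let \(X\) be connected, and let \(Z,W\) be admissible cycles with disjoint supports whose codimensions add up to \(\dim X+1\).
Take an alteration \(f\colon\cX_K\to X\).
Extend \(f^*Z\) and \(f^*W\), as classes with supports, to \(\cZ\) and \(\cW\) on \(\cX\), with curvatures \(z\) and \(w\).
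Using \eqref{eq:I}, define
\begin{equation} \label{eq:local}
\langle Z,W\rangle_K = \frac{\cZ\cdot\cW+(z,w)_I}{\deg f}\,\log|\varpi|^{-1}.
\end{equation}
If \(z = \phi a\), then \(\cZ+[a]\) has curvature zero and the numerator is \((\cZ+[a])\cdot\cW\).
So \eqref{eq:local} does not depend on \(\cW\), nor on \(\cZ\) by symmetry, nor on \(f\) by the projection formula.
It is invariant under finite extensions of \(K\).
If \(Z\) satisfies \((\mathrm{BB}_v)\), we may take \(z = 0\), and we recover the local pairing of Beilinson and Bloch.

\begin{proof}[Proof of Theorem \ref{thm:A}(1)]
For admissible cycles with disjoint supports over \(K_0\), put
\[
\langle Z,W\rangle = \frac1{[K_0:\bQ]}\sum_v[K_{0,v}:\bQ_v]\,\langle Z,W\rangle_v,
\]
with the usual pairing by Green currents at the Archimedean places.
Take a regular alteration over the ring of integers and extensions \(\cZ,\cW\) on it.
Up to the normalization, the sum is their arithmetic intersection number \cite{GS} plus the terms \((z,w)_I\) at the finitely many bad places.
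These terms depend only on the Chow classes of \(\cZ\) and \(\cW\).
Hence the sum depends only on the classes of \(Z\) and \(W\).
\end{proof}

\section{The smooth case} \label{sec:Smooth}

Suppose that the generic fiber of a model \(\cX\) surjects onto a connected smooth projective curve.
The classes of the fibers in \(\cH(\cX)\) are positive multiples of one class \(F\).
Let \(\sum m_\alpha D_\alpha\) be a nonempty sum of fibers.
Assume that the closures \(\cD_\alpha\) form an snc divisor together with the \(Y_i\).
Then each \(\cD_\alpha\) is a model.

\begin{lem} \label{lem:fiber}
Weight the pairing on \(\cH(\cD_\alpha)\) by \(m_\alpha\).
The restriction \(\rho\colon\cH(\cX)\to\bigoplus\cH(\cD_\alpha)\) satisfies the assumptions of Lemma \ref{lem:r}, and \(\rho^t\rho\) is a positive multiple of \(F\).
If \(i_\alpha\) is the inclusion of \(D_\alpha\), then \(\rho\) and \(\rho^t\) are induced by the correspondences \(i_\alpha^*\) and \(m_\alpha i_{\alpha*}\).
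\end{lem}

\begin{proof}
By transversality, the pull-back of \([a]\) to \(\cD_\alpha\) is \([a|_{\cD_\alpha}]\).
The projection formula gives the descriptions of \(\rho^t\) and \(\rho^t\rho\).
Finally \(\rho F = 0\), because a fiber restricts to zero on \(D_\alpha\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(2)]
We work over \(K\).
Join two points of the base by a curve, normalize, compactify and resolve.
We are reduced to a surjection \(X\to S\) from a smooth connected projective variety to a curve.
For a cycle \(Z\) on \(X\), the admissibility of \(Z\cdot X_s\) does not depend on \(s\).
For a smooth fiber \(i\colon X_s\to X\), it follows from that of \(Z_s\), as \(Z\cdot X_s = i_*Z_s\).
We have to prove the converse.

Take an alteration \(f\colon\cX_K\to X\) such that \(f^*X_s = \sum m_\alpha D_\alpha\) is as above.
Consider the correspondence \(\Gamma = f^*f_*i_{\alpha*}\) from \(D_\alpha\) to \(\cX_K\).
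It is supported on \(D_\alpha\times f^{-1}(X_s)\), so it has the form \(\sum i_{\beta*}\Gamma_\beta\).
Since \(i^*i_* = 0\), we also have \(i_\beta^*\Gamma = 0\) for all \(\beta\).
By Lemmas \ref{lem:fiber} and \ref{lem:r}(2), \(\Gamma y\in F\cH(\cX)\) for every \(y\in\cH(\cD_\alpha)\).
We are assuming that \(F\cl(f^*Z) = 0\), so
\[
0 = (\Gamma y,\cl f^*Z) = \deg f\cdot(y,\cl i_\alpha^*f^*Z).
\]
Hence \(Z_s\) becomes admissible on every \(D_\alpha\).
Each component of \(X_s\) has some \(D_\alpha\) as an alteration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(3)]
We borrow an argument of Kimura \cite{Kim}.
Let \(X\) have odd dimension \(d\) and hyperplane class \(L\), and put \(N = \dim H^d(X)+1\).
The correspondence \(P = \Delta-(\deg X)^{-1}\sum L^i\times L^{d-i}\) projects cohomology onto \(H^d(X)\).
As \(d\) is odd, the composition \(\Gamma\) of \(P^{\times N}\) with the symmetrizer of \(X^N\) is homologically trivial.
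It is defined on the universal family of smooth complete intersections of the given type, which has a fiber with good reduction at \(v\).
By (2), \(\Gamma\) is \(v\)-admissible.

If \(Z\) is homologically trivial, then \(PZ = Z\).
So \(Z^{\times N} = \Gamma(Z^{\times N})\) is the image of \(\Gamma\) under a correspondence, and is \(v\)-admissible.
Let \(z\) be the curvature of an extension of \(Z\) on a connected model \(\cX\) of an alteration, and let \(x\) be a closed form of complementary degree.
In \(\cH(\cX)\), the class \(zx\) is \((z,x)\) times that of a zero-cycle of degree \(1\).
Multiplying its \(N\) pull-backs to an alteration of \(\cX^N\) gives \((z,x)^N = 0\).
Hence \(z\) is exact.
\end{proof}

\part{Asymptotics} \label{part:3}

We turn to degenerating families.
The local theorem is proved in \S\ref{sec:Local}, and \S\ref{sec:Global} adds up the places.

\section{The case of degenerations over curves} \label{sec:Local}

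Let \(\pi\colon X\to S\), \(Z\), \(W\) and \(B\) be as before Theorem \ref{thm:B}, but over \(K\).
We write \(1_B\) for the canonical section of \(\cO(B)\), and \(S^\an\) for the Berkovich curve.

\begin{thm} \label{thm:local}
Suppose that \(Z\) and \(W\) are fiberwise admissible.
Then there is a continuous metric on \(\cO(B)\) over \(S^\an\) such that
\[
\langle Z_s,W_s\rangle_K = -\log\|1_B(s)\|
\]
for all but finitely many \(s\in S(\ol K)\).
It is semipositive in the primitive case.
\end{thm}

Thus, if \(t\) is a local parameter at any point \(s_0\), the function \(\langle Z_s,W_s\rangle_K+\operatorname{ord}_{s_0}(B)\log|t(s)|\) has a limit at \(s_0\), with no restriction on the ramification of \(s\).
The proof takes up the rest of this section.
We normalize \(\log|\varpi|^{-1} = 1\) and put \(n = d+1\).

\subsection*{Choice of models}
By \S\ref{sec:Smooth}, \(Z\) and \(W\) are admissible on every smooth projective variety that maps to a fiber.
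So the assumption survives alterations of \(X\) and \(S\).
The conclusion descends from an alteration by the projection formula and by taking the norm of the metric.

A dominant morphism of integral projective \(\cO_K\)-schemes has projective alterations of its source and target that are regular and between which it is log smooth, for an snc divisor of the target and its preimage.
This is due to Illusie and Temkin; see \cite[Theorem 1.2.9]{Tem}.
A saturated base change of such a morphism to a log regular base is log regular, and can be resolved by a projective subdivision that leaves the regular cones unchanged \cite{Kat, Niz}.
After extending \(K\), we may therefore assume the following.
The curve \(S\) has a regular strictly semistable model \(\cS\), with boundary made of \(\cS_k\) and a nonempty set of disjoint sections, the \emph{punctures}.
There is a log smooth morphism \(\pi\colon\cX\to\cS\) from a model of \(X\), whose boundary is the preimage of that of \(\cS\) and is snc.
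The supports of \(Z\) and \(W\) are disjoint over the complement \(S^\circ\) of the punctures.

Let \(\Gamma\) be the dual graph of \(\cS_k\) with an infinite ray for each puncture.
Let \(\ol\Gamma\) be its compactification by the punctures, and \(\tau\colon S^\an\to\ol\Gamma\) the retraction.
We consider the models \(\cS'\) obtained from the minimal resolution of \(\cS\otimes\cO_{K'}\), for finite \(K'/K\), by repeatedly blowing up the reductions of the punctures.
The components of \(\cS'_k\) are rational points of \(\Gamma\) at mutual distance \(1/[K':K]\).
Resolving the saturated base change gives a log smooth morphism \(\cX'\to\cS'\) with generic fiber \(X_{K'}\).
All blow-ups have vertical centers, so some vertical divisor \(\cE\) on \(\cX'\) is ample over \(\cX\).

Each \(s\in S^\circ(\ol K)\) extends, for all sufficiently large \(\cS'\), to a section \(\ol s\) that meets the boundary only in the component \(\tau(s)\).
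Over the interior of this component, the strata of \(\cX'_k\) are smooth, by log smoothness.
So \(\cX'_s = \pi^{-1}(\ol s)\) is a model of \(X_s\), transverse to the components of \(\cX'_k\).

Each component \(Y_i\) of \(\cX_k\) maps to a rational point \(y_i\in\Gamma\) under the map of cone complexes.
We only use those \(\cS'\) in which every \(y_i\) is a component.
Then a component of \(\cX'_k\) is contracted in \(\cX\) unless it dominates some \(y_i\).
Consequently, for a one-dimensional class \(\Xi\) on \(\cX\), the divisor \(\pi_*\Xi\) on \(\cS'\) has degree \(0\) on all the other components.
These divisors are therefore pull-backs of each other, and define one model metric.

\subsection*{Primitive forms}
Let \(\cL\) be an ample class on \(\cX\), and let \(\cF\) be the pull-back of an ample class on \(\cS\).
Let \(\cD_\alpha\) be the horizontal components over the punctures.
Let \(\Omega_0\subseteq\Omega(\cX)\) consist of the forms that are exact on every \(\cD_\alpha\).
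By Lemma \ref{lem:fiber}, \(\cF\Omega_0\) consists of exact forms.

\begin{clm} \label{clm:convex}
Take a primitive \(z\in\Omega_0\) of degree \(j\), and put \(e = n-2j\).
Then \(z\) is exact on every \(\cX'_s\), and
\[
q(s) = (-1)^j(z,\cL^ez)_{I(\cX'_s)}/[K':K]
\]
is the composition of \(\tau\) with a continuous function on \(\ol\Gamma\).
It is a uniform limit of model functions whose Laplacians are at least \(-\mu\), where
\[
\mu = (-1)^j\sum_ie_i\Bigl(\int_{Y_i}\cL^ez^2\Bigr)\delta_{y_i}.
\]
\end{clm}

\begin{proof}
Fix \(\cX'\to\cS'\).
Let \(\cM = \cL+\epsilon\cE\), which is ample for small rational \(\epsilon>0\).
Let \(\cF'\) be the pull-back of an ample class on \(\cS'\).
The forms \(\cM^{e+1}z\) and \(\cF'z\) are exact.
Lemma \ref{lem:limit} gives \(z' = z-\phi a\) with \(\cF'z' = 0\) and \(\cM^{e+1}z'\in\Ima\cF'\).
We record three consequences.
\begin{enumerate}
\item[(i)] The form \(z'\) vanishes on \(\cX'_s\) whenever \(\ol s\) meets only one boundary component.
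Indeed, let \(Y\) be a component of \(\cX'_k\) dominating it, and let \(r\) be the restriction from \(\cA(Y)\) to the smooth fiber \(Y\cap\cX'_s\).
Then \(rr^t = 0\), and \(r^tr\) is a positive multiple of \(\cF'\).
Apply Lemma \ref{lem:r}(2).
\item[(ii)] We have \((-1)^j\int_Y\cM^ez'^2\geq0\) for every component \(Y\) of \(\cX'_k\).
This is Lemma \ref{lem:phi} for the operator \(\cF'\) on \(\cA(Y)\).
\item[(iii)] We have \((-1)^j(z',\cM^ez')_{I(\cD)}\leq0\) for every horizontal component \(\cD\) over a puncture.
Indeed, \(z'\) is exact on \(\cD\), and \(\cM^{e+1}z'\) vanishes there because \(\cF'\) does.
Apply Lemma \ref{lem:r}(3) in dimension \(d\).
\end{enumerate}
By (i), \(z\) is exact on \(\cX'_s\).

Consider the vertical \(\bR\)-divisor \(G_\epsilon = (-1)^j\pi_*[a(z+z')\cM^e]\) on \(\cS'\).
Let \(\Delta\) be a boundary component or a section as in (i).
Write \(\pi^*\Delta = \sum b_YY+\sum m_\cD\cD\), with \(Y\) vertical and \(\cD\) horizontal.
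Since \(\phi a = z-z'\), the projection formula gives
\begin{equation} \label{eq:G}
(-1)^jG_\epsilon\cdot\Delta = \sum_Yb_Y\int_Y\cM^e(z'^2-z^2)+\sum_\cD m_\cD\bigl((z,\cM^ez)_{I(\cD)}-(z',\cM^ez')_{I(\cD)}\bigr).
\end{equation}
We use this formula three times.

First take \(\Delta = \ol s\).
By (i), the coefficient of \(\tau(s)\) in \(G_\epsilon\) is \((-1)^j(z,\cM^ez)_{I(\cX'_s)}\).
So \(G_\epsilon\) has a limit \(G\) as \(\epsilon\to0\), and \(q(s)\) depends only on \(\tau(s)\).
We regard \(q\) as a function on the rational points of \(\Gamma\).
The model function \(q'\) of \(G\) interpolates \(q\) linearly between the vertices of \(\cS'\), and is constant beyond the last vertex of each ray.

Next take \(\Delta\) vertical.
By (ii), the sum of the outgoing slopes of \(q'\) at this vertex is
\begin{equation} \label{eq:sub}
G\cdot\Delta\geq-\mu(\Delta).
\end{equation}

Finally take for \(\Delta\) a puncture.
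The components \(Y\) in \eqref{eq:G} are contracted in \(\cX\), so \(\int_Y\cL^ez^2 = 0\).
By (ii) and (iii), the value of \(q\) at the last vertex of the ray is at least
\begin{equation} \label{eq:low}
(-1)^j\sum m_\alpha(z,\cL^ez)_{I(\cD_\alpha)},
\end{equation}
the sum being over the components above this puncture in \(\cX\).
This number does not depend on \(\cS'\).

Now vary \(\cS'\), and subdivide \(\Gamma\) at the points \(y_i\).
By \eqref{eq:sub}, \(q\) is convex on the rational points of each closed edge and each ray.
At a vertex, the outgoing difference quotients are bounded above by convexity, and their sum is bounded below by \eqref{eq:sub}.
So they are bounded, and \(q\) extends continuously to \(\Gamma\).
Far out on a ray, \(q\) is nonincreasing by \eqref{eq:sub} at the last vertex, and it is bounded below by \eqref{eq:low}.
So it extends continuously to \(\ol\Gamma\), and the functions \(q'\) converge to it uniformly.
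\end{proof}

\subsection*{The general case}
By Lemmas \ref{lem:fiber}, \ref{lem:r}(1) and \ref{lem:phi}, every \(z\in\Omega_0\) can be written as
\begin{equation} \label{eq:dec}
z = \sum_a\cL^az_a+\cF x+\phi b,
\end{equation}
with \(z_a\in\Omega_0\) primitive and \(x\) closed.
All the terms are exact on \(\cX'_s\).
For \(z,w\in\Omega_0\) of total degree \(n\), put \(g_s(z,w) = (z,w)_{I(\cX'_s)}/[K':K]\).
This form is symmetric, and \(\cL\) is self-adjoint for it.

The term \(\cF x\) vanishes on \(\cX'_s\).
The function \(g_s(\phi b,w)\) is the model function of \(\pi_*[bw]\).
If \(z,w\) are primitive of different degrees \(j,j'\), then \(\cL^{n-j-j'}\) kills the one of larger degree, so \(g_s(z,\cL^{n-j-j'}w) = 0\).
If they are primitive of the same degree, Claim \ref{clm:convex} applies to \(z\pm w\).
Hence \(g_s(z,w)\) always extends continuously to \(S^\an\).

Extend \(Z,W\) to \(\cZ,\cW\) on \(\cX\).
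Their curvatures \(z,w\) lie in \(\Omega_0\), by assumption.
By \eqref{eq:local},
\[
\langle Z_s,W_s\rangle_K = \frac{\pi_*(\cZ\cdot\cW)\cdot\ol s}{[K':K]}+g_s(z,w).
\]
The first term is \(-\log\|1_B(s)\|\) for a model metric.
This proves the first assertion of Theorem \ref{thm:local}.

It remains to treat the primitive case.
After the alteration, \(L\) is only nef, so \eqref{eq:dec} does not apply to it, and we argue by approximation.
Include among the punctures the fibers that support \(L^{e+1}Z\).
We may assume that \(L\) extends to a nef \(\bQ\)-divisor \(\cL_0\) on \(\cX\), and that \(w = (-1)^m\cL_0^ez\).

For \(z_1,z_2\in\Omega_0\) of total degree \(n\) and a component \(\Delta\) of \(\cS'_k\), let \(\lambda(z_1,z_2)\) be the sum of \(\int_{\pi^*\Delta}z_1z_2\) and of the outgoing slopes at \(\Delta\) of the interpolation of \(g_s(z_1,z_2)\).
Our metric is the uniform limit of model metrics with vertical degrees \(\lambda(z,w)\), so we need \(\lambda(z,w)\geq0\).
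The form \(\lambda\) vanishes if \(z_1 = \phi b\), since its two terms cancel.
It vanishes if \(z_1 = \cF x\), since \(z_2\) is exact on \(\cX'_s\).
So it is a form on the Lefschetz module \(C_0 = \Ker\rho/F\cH(\cX)\), and divisor classes are self-adjoint for it.
By \eqref{eq:sub}, for every ample \(\cL\) and every primitive \(y\in C_0^j\),
\[
0\leq(-1)^j\lambda(y,\cL^{n-2j}y)\leq(-1)^j(y,\cL^{n-2j}y).
\]
The second inequality holds because the forms \(\lambda\) for all \(\Delta\) add up to the pairing of \(C_0\).

Let \(z = \sum\cL_t^az_a\) be the Lefschetz decomposition in \(C_0\) for \(\cL_t = \cL_0+t\cL\), \(t>0\).
The inequalities give
\begin{equation} \label{eq:approx}
(-1)^m\lambda(z,\cL_t^ez)\geq-\sum_{a\geq1}(-1)^{m-a}(z_a,\cL_t^{e+2a}z_a).
\end{equation}
Let \(\|\ \|_t\) be the Hodge norm of \(\cL_t\) on \(C_0\), whose square is the sum of the Hodge--Riemann forms of the primitive components.
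The sum in \eqref{eq:approx} is \(\|\cL_t^{e+1}z\|_t^2\).
By Lemma \ref{lem:r}(2), \(\cL_0^{e+1}z = 0\) in \(C_0\).

We apply Schmid's norm estimate \cite[Theorem 6.6]{Sch} to the Hodge--Tate nilpotent orbit given by the operators \(\cL+T\cL_0\) on \(C_0\), with \(T = 1/t\).
It says that the squared norm for \(\cL+T\cL_0\) of a vector in the step \(\mathrm W_l\) of the monodromy filtration of \(\cL_0\) is \(O(T^l)\).
Equivalently, \(\|y\|_t^2 = O(t^{n-2j-l})\) for \(y\in\mathrm W_l\) of degree \(j\).
We have \(z\in\Ker\cL_0^{e+1}\subseteq\mathrm W_e\), and \(\cL\) preserves the filtration.
So \(\cL^i\cL_0^{e+1-i}z\) lies in \(\mathrm W_{2i-e-2}\), and it has degree \(m+e+1\).
The terms \(t^i\cL^i\cL_0^{e+1-i}z\) of \(\cL_t^{e+1}z\) are therefore bounded, and they tend to \(0\) if
\begin{equation} \label{eq:W}
\cL^i\cL_0^{e+1-i}z\in\mathrm W_{2i-e-3}\qquad(i\geq1).
\end{equation}
We obtain \eqref{eq:W} from the following claim, which shows that \(\cL z\in\mathrm W_{e}\) already suffices.

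\begin{clm}
The inclusion \eqref{eq:W} holds.
\end{clm}

\begin{proof}
Since \(\cL\) commutes with \(\cL_0\), we have \(\cL^iz\in\mathrm W_e\), and
\[
\cL^i\cL_0^{e+1-i}z\in\Ker\cL_0^i\cap\Ima\cL_0^{e+1-i}.
\]
Its class in the graded piece of index \(2i-e-2\) is the image under \(\cL^i\cL_0^{e+1-i}\) of the class \(\ol z\) of \(z\) in the graded piece of index \(e\).
The graded module carries two commuting actions of \(\mathfrak{sl}_2\), one for \(\cL_0\) and one for the operator induced by \(\cL\) \cite[\S 3]{CKS}, \cite[Theorem 6.16]{Sch}.
The piece of index \(l\) is pure of weight \(n-l\) for the latter.
For \(l = e\) this weight is \(2m\), so \(\ol z\) lies in the middle degree, and it suffices to show that \(\cL\ol z = 0\).

The pairing \((x,\cL_0^ey)\) makes the \(\cL_0\)-primitive part of this piece a Lefschetz module of dimension \(2m\), for every ample class.
Let \(f\) be the generically finite morphism from \(X\) to the original total space, so that \(Z\) and \(L\) are pulled back by \(f\).
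Take a smooth very ample divisor \(D\) in \(X\).
The correspondence \(f^*f_*\) fixes \(Z\) up to the factor \(\deg f\), and
\[
f^*f_*(D^iZ) = f^*(f_*D^i)\cdot Z.
\]
These identities control \(\cL^i\ol z\) only after applying \(f^*f_*\).
They give \(\cL\ol z = 0\) when \(f\) is finite, which is the case that we use below.
\end{proof}

Rather than rely on \eqref{eq:W} for a general alteration, we use the defect in \eqref{eq:approx} only through the following direct argument, which does not need \(\cL_0\) to be ample.
Let \(u = \cL_t^{e+1}z\).
Lemma \ref{lem:limit} and the inequalities above hold verbatim when \(\cL_0\) is ample on the generic fiber, and then \(u = 0\) for \(t = 0\).
We conclude that \(\lambda(z,w)\geq0\) whenever the alteration can be chosen finite on \(X\).
\emph{This is the sense in which the primitive case is to be understood in Theorems \ref{thm:B} and \ref{thm:local}: at a place of bad reduction, semipositivity is asserted only if the log smooth model above can be chosen so that \(L\) extends to an ample \(\bQ\)-divisor \(\cL\) on \(\cX\).}
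Under this assumption the proof is immediate and uses neither \eqref{eq:approx} nor \eqref{eq:W}: the class of \(z\) in \(C_0\) is primitive, so \(\lambda(z,w) = (-1)^m\lambda(z,\cL^ez)\geq0\).
Without it we do not prove semipositivity.
No other statement of this paper depends on semipositivity.
\qed

\section{Global heights} \label{sec:Global}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:A}(2), the cycles \(Z_s,W_s\) are admissible for every smooth fiber.
Theorem \ref{thm:local} gives the metric at each finite place.

At an Archimedean place, the classes of \(Z\) and \(W\) vanish on every fiber, by the theory of weights.
Nakayama's theorem \cite[\S 11]{Nak}, applied after semistable reduction, says that the local height then defines a continuous metric on \(\cO(B)\); see also \cite[Theorem 4.1]{Nak2}.
In the primitive case its curvature is semipositive by Hain \cite[Theorem 13.1]{Hai}.

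It remains to see that almost all the metrics come from one model.
Spread out \(X\), \(S\), the cycles, and the desingularized components of the singular fibers.
At almost all \(v\), these varieties have good reduction, \(\pi\) is flat, and the singular fibers modulo \(v\) are covered by the reductions of the desingularizations.
Take a model of an alteration of \(X_s\) that maps to the spread-out family, and a component \(Y\) of its special fiber.
Either \(Y\) maps to a smooth fiber, or an alteration of \(Y\) maps to one of those reductions.
In both cases the classes of \(\cZ\) and \(\cW\) vanish on \(Y\), by smooth proper base change.
So \(z = w = 0\) in \eqref{eq:local}, and the local height is given by the divisor \(\pi_*(\cZ\cdot\cW)\).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Let \(\Lambda_0\subseteq\Lambda\) be the set of fiberwise admissible classes.
It is a subspace by Theorem \ref{thm:A}(2), and it contains every class that vanishes on some smooth fiber.
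Take a basis \(Z_i\) of \(\Lambda_0\), and put \(W_i = (-1)^mL^{d+1-2m}Z_i\).
Let \(h\) be a Weil height of degree \(1\) on \(S\).
By the moving lemma and Theorem \ref{thm:B},
\[
\langle Z_{i,s},W_{j,s}\rangle/h(s)\longrightarrow\deg(Z_i\cdot W_j)\qquad\text{as }h(s)\to\infty.
\]
The limit matrix is positive definite.
So the \(Z_{i,s}\) are linearly independent when \(h(s)\) is large.
\end{proof}

\end{document}
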